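# Multilinear singular integrals with kernels in the Hardy space of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the multilinear version of the theorem of Connett and Ricci–Weiss, in every dimension and for every degree of multilinearity. If $\Omega\in H^1(S^{mn-1})$ has mean zero, then the $m$-linear singular integral with kernel $\Omega(y/|y|)|y|^{-mn}$ maps $L^{p_1}(\mathbb R^n)\times\dots\times L^{p_m}(\mathbb R^n)$ to $L^p(\mathbb R^n)$ for all Hölder exponents with $1<p_1,\dots,p_m,p<\infty$. Its truncations satisfy maximal, variational and jump inequalities. For $n\ge2$ this range of exponents is exact.

## 1. Introduction

Fix $m\ge2$ and $n\ge1$, and put $d=mn$. Let $\mathbb S$ be the unit sphere of $(\mathbb R^n)^m$, with surface measure $\sigma$. For $\Omega\in L^1(\mathbb S)$ and $\vec f=(f_1,\dots,f_m)$, define

$$
A^\Omega_t\vec f(x)=\int_{\mathbb S}\Omega(\theta)\prod_{i=1}^m f_i(x-t\theta_i)\,d\sigma(\theta),
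$$

$$
T^\Omega_\varepsilon\vec f(x)=\int_{|y|>\varepsilon}\frac{\Omega(y/|y|)}{|y|^{d}}\prod_{i=1}^m f_i(x-y_i)\,dy=\int_\varepsilon^\infty A_t^\Omega\vec f(x)\,\frac{dt}t .
$$

Write $T^\Omega=\lim_{\varepsilon\to0}T^\Omega_\varepsilon$. We consider exponents satisfying

$$
1<p_1,\dots,p_m,p<\infty,\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_m}. \tag{E}
$$

An *atom of radius* $\rho\in(0,2]$ is a function $\omega$ on $\mathbb S$ such that, for some $\theta^*\in\mathbb S$,

$$
\operatorname{supp}\omega\subset\{|\theta-\theta^*|\le\rho\},\qquad \|\omega\|_\infty\le\rho^{1-d},\qquad\int\omega\,d\sigma=0 .
$$

The Banach space $H^1_0(\mathbb S)$ consists of the sums $\sum c_\nu\omega_\nu$ of atoms with $\sum|c_\nu|<\infty$, normed by the infimum of $\sum|c_\nu|$. It is the mean-zero part of the Hardy space of the sphere [5]. It contains every mean-zero function in $L\log L$ and is strictly larger: an atom of small radius $\rho$ can have $L\log L$ norm of order $\log(1/\rho)$.

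### Previous results

For linear operators, Calderón and Zygmund [2] treated $\Omega\in L\log L$. Connett [6] and Ricci and Weiss [20] extended this to $\Omega\in H^1_0$. For $H^1_0$ kernels, maximal truncations were bounded in [13, 15], and jump and variational inequalities were proved in [9].

The multilinear problem goes back to Coifman and Meyer [4]. Grafakos, He and Honzík [14] treated bilinear operators with $\Omega\in L^2$. Dosidis and Slavíková [11] reached $\Omega\in L^q$, $q>1$, for all $m$, and Park [19] bounded the maximal truncations. Bilinear results for $L(\log L)^A$ with certain $A>1$ are in [10, 1]. The best results known to me are the following two, both for mean-zero $\Omega$.

* **Dan and Xue [7]** treat $m=2$, $n=1$. They prove that $T^\Omega$ is bounded in the range (E) if $\Omega\in L^1$ and the even part of $\Omega$ lies in $H^1$. A smaller range was obtained earlier in [8].
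* **Cen [3]** treats all $m$ and $n$, with $\Omega\in L\log L$. Both $T^\Omega$ and its maximal truncation are then bounded for $1<p_i\le\infty$ and $1\le p<\infty$, and no larger Orlicz class works.

This leaves open whether $\Omega\in H^1_0$ suffices when $(m,n)\neq(2,1)$. We show that it does.

### New results

For a scalar family $F=(F_t)$ indexed by a subset of $\mathbb R$, let

$$
V^r(F)=\sup_{t_0<\dots<t_J}\Big(\sum_{l=1}^J|F_{t_l}-F_{t_{l-1}}|^r\Big)^{1/r}.
$$

Let $N_\lambda(F)$ be the supremum of those $J$ for which there are $s_1<t_1\le s_2<\dots\le s_J<t_J$ with $|F_{t_l}-F_{s_l}|>\lambda$ for every $l$. Below, both are taken in the parameter $\varepsilon\in(0,\infty)$, at each fixed $x$.

**Theorem 1.** *Let $m\ge2$, $n\ge1$ and $r>2$, and assume* (E). *For all $\Omega\in H^1_0(\mathbb S)$ and $f_i\in L^{p_i}(\mathbb R^n)$,*

$$
\Big\|\sup_{\varepsilon>0}|T^\Omega_\varepsilon\vec f|\Big\|_p+\big\|V^r(T^\Omega_\varepsilon\vec f)\big\|_p+\sup_{\lambda>0}\big\|\lambda N_\lambda(T^\Omega_\varepsilon\vec f)^{1/2}\big\|_p\le C\|\Omega\|_{H^1}\prod_{i=1}^m\|f_i\|_{p_i},
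$$

*where $C$ depends only on $m,n,r$ and the $p_i$. The limit $T^\Omega\vec f$ exists almost everywhere and in $L^p$, and obeys the same bound.*

The variational and jump estimates go beyond [3, 7] even for bounded $\Omega$.

**Theorem 2.** *Let $m,n\ge2$, $1\le p_i\le\infty$ and $1/p=\sum_i1/p_i$. If* (E) *fails, then there is $\Omega\in H^1_0(\mathbb S)$ for which no estimate $\|T^\Omega\vec f\|_p\le C\prod_i\|f_i\|_{p_i}$ holds for all $f_i\in C_c^\infty(\mathbb R^n)$.*

So for $n\ge2$ the boundary cases $p=1$ and $p_i=\infty$, which [3] allows for $L\log L$, all fail for $H^1$. We do not decide these boundary cases for $n=1$. Section 7 gives two consequences of Theorem 1.

### Method

Dan and Xue use the method of rotations. They write the operator as a superposition of directional operators that are bounded uniformly in the direction. The superposing measure is obtained by differentiating in the angle, and the $H^1$ norm controls its total mass. Their directional operators are bilinear Hilbert transforms [21]. For general $m$ and $n$ they would be simplex Hilbert transforms, for which the required bounds are not known.

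We also use bounds uniform in the direction, for one atom and one relative frequency at a time. At radius $t$, an atom of radius $\rho$ has width $t\rho$. Consider inputs of frequency $2^j/(t\rho)$.

* Their contribution is dominated by a superposition of *positive* directional forms. The total mass is $O(1)$, and differentiating in the angle improves this to $O(2^j)$ for $j\le0$.
* These forms are bounded uniformly in the direction (Lemma 3). Radial averaging with two Littlewood–Paley factors is used for the same purpose by Cen [3], and I claim no novelty for that step.
* For $j>0$ we gain $2^{-j/4}$, *uniformly in $\rho$* (Proposition 5). This is the main new estimate. The high-frequency bound of [3] is in terms of $\|\Omega\|_\infty$, and it costs a factor $\log(1/\rho)$ on an atom.

The double dyadic decomposition goes back to [12]. The separation of long and short variations follows [16].

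Implicit constants depend only on $m,n$, the exponents and fixed cutoff functions. They never depend on the atom.

## 2. Variations and jumps

Fix a Schwartz function $\varphi$ on $\mathbb R^n$ with $\hat\varphi=1$ on $\{|\xi|\le1\}$ and $\hat\varphi=0$ on $\{|\xi|\ge2\}$. Let $P_l$ be the multiplier operator with symbol $\hat\varphi(2^{-l}\xi)$, and let $Q_l=P_l-P_{l-1}$.

Fix $1<p<\infty$ and $r>2$. For a family $F=(F_t(x))$, let $[F]$ denote either $\|V^r(F)\|_p$ or $\sup_\lambda\|\lambda N_\lambda(F)^{1/2}\|_p$. Both choices have the following properties.

**(O1)** $[F]\le\|V^2(F)\|_p\le\|V^1(F)\|_p$.

**(O2)** If $|F_t-F_s|\le\sum_\nu|F^\nu_t-F^\nu_s|$ for all $s,t$, then $[F]\le C_p\sum_\nu[F^\nu]$.

**(O3)** If, for almost every $x$, $F^\nu_t(x)\to F_t(x)$ for all $t$, then $[F]\le\liminf_\nu[F^\nu]$.

**(O4)** $[(P_lh)_{l\in\mathbb Z}]\lesssim\|h\|_p$.

Property (O1) is immediate, and (O3) follows from Fatou's lemma.

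Property (O4) is the Lépingle–Bourgain inequality in the form given by Jones, Seeger and Wright [16]. They prove it for the dyadic dilates of any compactly supported finite measure whose Fourier transform has power decay. Apply this to a smooth bump of integral one. The difference from $P_l$ is controlled by a Littlewood–Paley square function, by (O1) and (O2).

For variations, (O2) is the triangle inequality. For jumps it is due to Mirek, Stein and Zorin-Kranich [17]. Here is a direct proof.

Fix $\lambda>0$ and $R\in\mathbb N$. Put $J=\min(N_\lambda(F),R)\mathbf 1_{|x|\le R}$ and $W=\int J^{p/2}$; we may assume $W>0$. At each $x$ choose $J(x)$ jumps of $F$. The layer-cake formula gives

$$
\lambda J\le\sum_\nu\int_0^\infty\min\big(J,N_\tau(F^\nu)\big)\,d\tau .
$$

Let $\gamma=\min(1,p/2)>1/2$. From $\min(J,N)\le J^{1-\gamma}N^\gamma$ and Hölder's inequality,

$$
\int_{J>0}J^{p/2-1}\min\big(J,N_\tau(F^\nu)\big)\le W\min\Big\{1,\Big(\frac{[F^\nu]}{\tau W^{1/p}}\Big)^{2\gamma}\Big\}.
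$$

Integrating in $\tau$ yields $\lambda W\le C_pW^{1-1/p}\sum_\nu[F^\nu]$. Letting $R\to\infty$ proves (O2).

## 3. An estimate uniform in the direction

**Lemma 3.** *Assume* (E) *and put $p_0=p'$. Let $a\ne b$ belong to $\{0,\dots,m\}$. Given measurable $F_{i,k}\ge0$ on $\mathbb R^n$, set*

$$
G_i=\Big(\sum_kF_{i,k}^2\Big)^{1/2}\quad(i=a,b),\qquad G_i=\sup_kF_{i,k}\quad(i\ne a,b).
$$

*Then for all $v_0,\dots,v_m\in\mathbb R^n$ and all $R_k>0$,*

$$
\sum_k\int_{R_k}^{2R_k}\!\int_{\mathbb R^n}\prod_{i=0}^mF_{i,k}(x-tv_i)\,dx\,\frac{dt}t\lesssim\prod_{i=0}^m\|G_i\|_{p_i}.
$$

*Proof.* We may assume that every $G_i$ is finite. Write $F_{a,k}=\alpha_kG_a$ and $F_{b,k}=\beta_kG_b$, where $\sum\alpha_k^2\le1$ and $\sum\beta_k^2\le1$ pointwise. The integrand is at most

$$
\tfrac12\big(\alpha_k(x-tv_a)^2+\beta_k(x-tv_b)^2\big)\prod_{i=0}^mG_i(x-tv_i).
$$

By symmetry it suffices to treat the term with $\alpha_k$. Replace $x$ by $x+tv_a$ and use $\sum_k\alpha_k(x)^2\le1$. This term then contributes at most

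$$
\int G_a(x)\,\sup_{R>0}\frac1R\int_0^R\prod_{i\ne a}G_i\big(x-t(v_i-v_a)\big)\,dt\,dx. \tag{3.1}
$$

Put $q=p_a'>1$ and $s_i=p_i/q$, so that $\sum_{i\ne a}1/s_i=1$. Let
$$M_wh(x)=\sup_{R>0}\frac1R\int_0^R|h(x-tw)|\,dt.$$
By the one-dimensional maximal theorem, $M_w$ is bounded on $L^q(\mathbb R^n)$ uniformly in $w\in\mathbb R^n$.

Hölder's inequality in $t$ bounds the supremum in (3.1) by $\prod_{i\ne a}(M_{v_i-v_a}G_i^{s_i})^{1/s_i}$. The $i$th factor has $L^{p_i}$ norm
$$\|M_{v_i-v_a}G_i^{s_i}\|_q^{1/s_i}\lesssim\|G_i\|_{p_i}.$$
Hölder's inequality in $x$ finishes the proof. ∎

## 4. Smoothing at the width of an atom

For distinct $a,b\in\{1,\dots,m\}$, write

$$
\Pi_a(\vec g)=\|g_a\|_2\prod_{i\ne a}\|g_i\|_\infty,\qquad \Pi_{a,b}(\vec g)=\|g_a\|_2\|g_b\|_2\prod_{i\ne a,b}\|g_i\|_\infty .
$$

**Lemma 4.** *Let $B\in L^2(\mathbb R^d)$ be supported in a ball of radius $2$, and put*
$$\mathcal B_t\vec g(x)=\int B(y)\prod_{i=1}^mg_i(x-ty_i)\,dy.$$
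*If $\hat g_a$ is supported in $\{|\xi|\ge\lambda\}$, then*

$$
\int_1^2\|\mathcal B_t\vec g\|_2\,dt\lesssim\lambda^{-1/2}\|B\|_2\,\Pi_a(\vec g),\qquad
\int_1^2\|\mathcal B_t\vec g\|_1\,dt\lesssim\lambda^{-1/2}\|B\|_2\,\Pi_{a,b}(\vec g).
$$

*The constants do not depend on the centre of the ball.*

*Proof.* First let $h\in L^2(\mathbb R^n)$ be supported in any ball of radius $O(1)$, and let $e$ be a unit vector. The function $s\mapsto\hat h(se)$ is the Fourier transform of $u\mapsto\int_{e^\perp}h(ue+w)\,dw$. The latter has $L^2(\mathbb R)$ norm $\lesssim\|h\|_2$, by Cauchy–Schwarz. Plancherel's theorem therefore gives

$$
\int_1^2|\hat h(t\xi)|^2\,dt\lesssim|\xi|^{-1}\|h\|_2^2. \tag{4.1}
$$

We prove both assertions by pairing with a function $g_0$. For the first, take $g_0\in L^2$ and set $b=0$. For the second, take $g_0\in L^\infty$. In the rest of this proof, $i$ ranges over $\{0,\dots,m\}$.

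Put $y_0=0$ and $z_i=y_i-y_b$ for $i\neq b$. The map $y\mapsto z$ is linear with determinant $\pm1$. Write $B(y)=h_{z'}(z_a)$, where $z'=(z_i)_{i\ne a,b}$. On the support, $z_a$ and $z'$ each range over a ball of radius $O(1)$. Replacing $x$ by $x+ty_b$ gives

$$
\int g_0\,\mathcal B_t\vec g=\iint g_b(x)\prod_{i\ne a,b}g_i(x-tz_i)\Big[\int h_{z'}(z_a)g_a(x-tz_a)\,dz_a\Big]dx\,dz'.
$$

By Cauchy–Schwarz in $x$ and Plancherel, this is at most $D(t)\|g_b\|_2\prod_{i\ne a,b}\|g_i\|_\infty$ in modulus, where

$$
D(t)=\int\big\|\widehat{h_{z'}}(t\,\cdot)\,\hat g_a\big\|_2\,dz' .
$$

The function $D$ does not depend on $g_0$. By Cauchy–Schwarz in $t$, then (4.1), then Cauchy–Schwarz in $z'$,

$$
\int_1^2D(t)\,dt\lesssim\lambda^{-1/2}\|g_a\|_2\int\|h_{z'}\|_2\,dz'\lesssim\lambda^{-1/2}\|g_a\|_2\|B\|_2 .
$$

Taking the supremum over normalized $g_0$ for each $t$ proves the lemma. ∎

Now fix an atom $\omega$ of radius $\rho$ and centre $\theta^*$. Note that $\|\omega\|_1\lesssim1$. Write

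$$
A_t=A_t^\omega,\qquad R_k=2^{-k}/\rho,\qquad I_k=[R_k,2R_k).
$$

**Proposition 5.** *Let $k\in\mathbb Z$ and $j\ge1$. Suppose that $\hat g_a$ is supported in $\{|\xi|\ge2^{k+j-1}\}$. Then, with the supremum taken over intervals $I$,*

$$
\Big\|\sup_{I\subset I_k}\Big|\int_IA_t\vec g\,\frac{dt}t\Big|\Big\|_2\lesssim2^{-j/4}\,\Pi_a(\vec g),\qquad
\Big\|\int_{I_k}A_t\vec g\,\frac{dt}t\Big\|_1\lesssim2^{-j/4}\,\Pi_{a,b}(\vec g).
$$

*Proof.* By dilation we may assume $k=0$. Put $\lambda=2^{j-1}$ and $\delta=\frac12\rho\lambda^{-1/2}$, so that $\delta\le\lambda^{-1/2}\le1$. Define

$$
\tilde A_t=\frac1\delta\int_0^\delta A_{te^s}\,ds,\qquad B(y)=\frac{\omega(y/|y|)}{\delta\,|y|^d}\,\mathbf 1_{\{1\le\rho|y|\le e^\delta\}}.
$$

Polar coordinates show that $\tilde A_{\tau/\rho}=\mathcal B_\tau$. On the support of $B$,

$$
|y-\theta^*/\rho|\le\frac{e^\delta-1}\rho+1\le\frac{2\delta}{\rho}+1\le2 .
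$$

Also $\|B\|_\infty\le\rho/\delta=2\lambda^{1/2}$ and $\|B\|_1=\|\omega\|_1$, so $\|B\|_2\lesssim\lambda^{1/4}$. By Lemma 4, the function $\int_{I_0}|\tilde A_t\vec g|\,dt/t$ has $L^2$ norm $\lesssim\lambda^{-1/4}\Pi_a(\vec g)$ and $L^1$ norm $\lesssim\lambda^{-1/4}\Pi_{a,b}(\vec g)$.

It remains to compare $A_t$ with $\tilde A_t$. If $I\subset I_0$ has endpoints $\alpha<\beta$, then

$$
\Big|\int_I(A_t-\tilde A_t)\vec g\,\frac{dt}t\Big|\le\int_\alpha^{\alpha e^\delta}|A_t\vec g|\,\frac{dt}t+\int_\beta^{\beta e^\delta}|A_t\vec g|\,\frac{dt}t. \tag{4.2}
$$

The inequalities of Minkowski and Hölder give $\|A_t\vec g\|_2\lesssim\Pi_a(\vec g)$ and $\|A_t\vec g\|_1\lesssim\Pi_{a,b}(\vec g)$ for all $t$. For $I=I_0$, the right side of (4.2) therefore has $L^1$ norm $\lesssim\delta\,\Pi_{a,b}(\vec g)$. For arbitrary $I\subset I_0$, it is at most

$$
2\delta^{1/2}\Big(\int_{1/\rho}^{2e/\rho}|A_t\vec g|^2\,\frac{dt}t\Big)^{1/2}.
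$$

This function does not depend on $I$, and its $L^2$ norm is $\lesssim\delta^{1/2}\Pi_a(\vec g)$. Since $\delta\le\delta^{1/2}\le\lambda^{-1/4}$, both estimates follow. ∎

## 5. Proof of Theorem 1

Write $\Pi=\prod_i\|f_i\|_{p_i}$.

### Step 1. Reduction to one atom

For every ball $D\subset\mathbb R^n$ and every $\varepsilon>0$,

$$
\int_D\int_\varepsilon^\infty\!\int_{\mathbb S}|\Omega(\theta)|\prod_i|f_i(x-t\theta_i)|\,d\sigma(\theta)\,\frac{dt}t\,dx\le C_{D,\varepsilon}\|\Omega\|_1\Pi. \tag{5.1}
$$

To see this, fix $\theta$ and choose $a$ with $|\theta_a|\ge m^{-1/2}$. Put $\psi(t)=\|f_a\|_{L^{p_a}(D-t\theta_a)}$. The integral of the product over $D$ is at most $|D|^{1/p'}\psi(t)\prod_{i\ne a}\|f_i\|_{p_i}$. Fubini's theorem gives
$$\int_{\mathbb R}\psi^{p_a}\le\sqrt m\,\operatorname{diam}(D)\,\|f_a\|_{p_a}^{p_a}.$$
Since $1/t\in L^{p_a'}(\varepsilon,\infty)$, (5.1) follows.

Thus, for almost every $x$, the function $\varepsilon\mapsto T^\Omega_\varepsilon\vec f(x)$ is well defined, is continuous, and tends to $0$ at infinity. Its supremum is therefore bounded by its $r$-variation. Where that variation is finite, the limit as $\varepsilon\to0$ exists. Convergence in $L^p$ will then follow by dominated convergence. So it suffices to prove
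$$[T^\Omega_\varepsilon\vec f]\lesssim\|\Omega\|_{H^1}\Pi.$$

Suppose we approximate $\Omega$ in $L^1$ and each $f_i$ in $L^{p_i}$. By (5.1), a subsequence of the corresponding truncated integrals converges, at almost every $x$, for all $\varepsilon$. By (O2) and (O3), we may therefore assume that $\Omega=\omega$ is an atom and that $\hat f_i\in C_c^\infty(\mathbb R^n\setminus\{0\})$. We use the notation $A_t,R_k,I_k$ of Section 4.

### Step 2. Frequency decomposition

Telescoping gives the finite sum

$$
f_1\otimes\dots\otimes f_m=\sum_{a=1}^m\sum_l\Big(\bigotimes_{i<a}P_{l-1}f_i\Big)\otimes Q_lf_a\otimes\Big(\bigotimes_{i>a}P_lf_i\Big).
$$

Fix an integer $c$ with $2^c\ge8m$. In each factor with $i\ne a$, split $P_{l'}=P_{l-c}+(P_{l'}-P_{l-c})$, where $l'$ is $l-1$ or $l$. We obtain $m2^{m-1}$ sums of the form $\sum_lg_{1,l}\otimes\dots\otimes g_{m,l}$. In each of them $g_{a,l}=Q_lf_a$ for a fixed $a$, and one of the following holds.

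* **Type I:** $g_{i,l}=P_{l-c}f_i$ for every $i\ne a$.
* **Type II:** $g_{b,l}=(P_{l'}-P_{l-c})f_b$ for some fixed $b\ne a$.

Fix one such sum. Put $\vec g_l=(g_{1,l},\dots,g_{m,l})$ and $g^\sharp_{i,l}=|g_{i,l}|+2^{-l}|\nabla g_{i,l}|$. The maximal theorem gives

$$
\big\|\sup_lg^\sharp_{i,l}\big\|_q\lesssim\|f_i\|_q\qquad(1<q\le\infty) \tag{5.2}
$$

for every $i$. The Littlewood–Paley theorem gives

$$
\Big\|\Big(\sum_l(g^\sharp_{i,l})^2\Big)^{1/2}\Big\|_q\lesssim\|f_i\|_q\qquad(1<q<\infty) \tag{5.3}
$$

for $i=a$, and also for $i=b$ in type II.

For $j\in\mathbb Z$, let

$$
F^j_\varepsilon=\sum_k\int_{I_k\cap(\varepsilon,\infty)}A_t\vec g_{k+j}\,\frac{dt}t .
$$

Only finitely many $k$ contribute. Every increment of $T^\omega_\varepsilon\vec f$ is the sum of the corresponding increments of the $F^j$, taken over all $j$ and over the $m2^{m-1}$ sums. By (O2), it suffices to find $\eta>0$ such that

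$$
[F^j]\lesssim2^{-\eta|j|/2}\,\Pi. \tag{5.4}
$$

Define the following functions of $x$:

$$
u_k=\int_{I_k}|A_t\vec g_{k+j}|\frac{dt}t,\qquad
w_k=\sup_{I\subset I_k}\Big|\int_IA_t\vec g_{k+j}\frac{dt}t\Big|,\qquad
z_k=\int_{I_k}A_t\vec g_{k+j}\frac{dt}t .
$$

They depend on $j$ and satisfy $|z_k|\le w_k\le u_k$. They make sense for arbitrary Lebesgue-space inputs $f_i$, and Steps 3 and 4 hold in that generality.

### Step 3. Rotations

We claim that, for all exponents satisfying (E),

$$
\|u\|_{L^p(\ell^2)}\lesssim\min(1,2^j)\,\Pi,\qquad\text{and in type II}\quad\|u\|_{L^p(\ell^1)}\lesssim\min(1,2^j)\,\Pi. \tag{5.5}
$$

We first find a positive measure $\mu_j$ on $\mathbb R^d$, of mass $\lesssim\min(1,2^j)$, such that

$$
|A_t\vec g_{k+j}(x)|\le\int\prod_{i=1}^mg^\sharp_{i,k+j}(x-tv_i)\,d\mu_j(v)\qquad(k\in\mathbb Z,\ t\in I_k). \tag{5.6}
$$

For $j>0$, take $d\mu_j=|\omega|\,d\sigma$.

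For $j\le0$, put $\theta^s=\theta^*+s(\theta-\theta^*)$. Since $\omega$ has mean zero,

$$
A_t\vec g_{k+j}(x)=\int_{\mathbb S}\omega(\theta)\int_0^1\frac d{ds}\prod_ig_{i,k+j}(x-t\theta^s_i)\,ds\,d\sigma(\theta).
$$

The derivative is at most $m\,t\rho\,2^{k+j}\prod_ig^\sharp_{i,k+j}(x-t\theta_i^s)$ in modulus, and $t\rho\,2^k\le2$ on $I_k$. So we may take $\mu_j$ to be $m2^{j+1}$ times the image of $|\omega|\,d\sigma\,ds$ under $(\theta,s)\mapsto\theta^s$.

Now pair $u$ with a nonnegative sequence in $L^{p'}(\ell^2)$ and insert (5.6). For each $v$, apply Lemma 3 with $v_0=0$ and distinguished indices $0$ and $a$. Then use (5.2) and (5.3), and integrate against $\mu_j$. This proves the first estimate in (5.5).

For the second, pair $\sum_ku_k$ with a single nonnegative function in $L^{p'}$, and use the distinguished indices $a$ and $b$.

### Step 4. Decay

We claim that there is $\eta\in(0,1]$, depending only on the exponents, such that

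$$
\|w\|_{L^p(\ell^2)}\lesssim2^{-\eta|j|}\,\Pi,\qquad\text{and in type II}\quad\|z\|_{L^p(\ell^1)}\lesssim2^{-\eta|j|}\,\Pi. \tag{5.7}
$$

For $j\le0$ this follows from (5.5). Let $j\ge1$. The function $g_{a,k+j}$ has spectrum in $\{|\xi|\ge2^{k+j-1}\}$. Apply Proposition 5 and sum in $k$, using (5.2) with $q=\infty$ and (5.3) with $q=2$. This gives

$$
\|w\|_{L^2(\ell^2)}\lesssim2^{-j/4}\,\Pi_a(\vec f),\qquad\text{and in type II}\quad\|z\|_{L^1(\ell^1)}\lesssim2^{-j/4}\,\Pi_{a,b}(\vec f). \tag{5.8}
$$

To interpolate, we linearize. Consider the scalar $m$-linear operators

$$
\vec f\longmapsto\sum_{|k|\le K}\gamma_k(x)\int_{I_k(x)}A_t\vec g_{k+j}(x)\,\frac{dt}t,
$$

with measurable coefficients $\gamma_k(x)$ and intervals $I_k(x)\subset I_k$. For $w$ we require $\sum_k|\gamma_k|^2\le1$. For $z$ we require $|\gamma_k|\le1$ and $I_k(x)=I_k$. It suffices to bound these operators uniformly in all the choices. They obey the corresponding bounds in (5.5) and (5.8).

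The points $(1/p_1,\dots,1/p_m)$ satisfying (E) form an open set. So the given point lies strictly between the point occurring in (5.8) and another point satisfying (E). The multilinear Riesz–Thorin theorem now gives (5.7).

### Step 5. Short and long variations

For $\varepsilon\in I_k$, write

$$
F^j_\varepsilon=E_\varepsilon+Z_k,\qquad E_\varepsilon=\int_\varepsilon^{2R_k}A_t\vec g_{k+j}\frac{dt}t,\qquad Z_k=\sum_{k'<k}z_{k'} .
$$

Consider the increments of $E$ along an increasing sequence. Those with both endpoints in $I_k$ have sum of squares at most $u_kw_k$. An increment with endpoints in different intervals $I_k$ and $I_{k'}$ has square at most $2w_k^2+2w_{k'}^2$. Each $k$ occurs in at most two increments of this second kind. Hence $V^2(E)^2\le5\sum_ku_kw_k$. By (O1), (5.5) and (5.7),

$$
[E]\lesssim\|u\|_{L^p(\ell^2)}^{1/2}\|w\|_{L^p(\ell^2)}^{1/2}\lesssim2^{-\eta|j|/2}\,\Pi .
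$$

Since $k$ is a monotone function of $\varepsilon$, it remains to bound $[Z]$ for the sequence $Z=(Z_k)_{k\in\mathbb Z}$.

In type II we have $V^1(Z)\le\sum_k|z_k|$, so (5.7) gives $[Z]\lesssim2^{-\eta|j|}\Pi$.

In type I, the choice of $c$ ensures that $z_k$ has spectrum in $\{2^{k+j-2}\le|\xi|\le2^{k+j+2}\}$. By Littlewood–Paley theory, $h=\sum_kz_k$ satisfies $\|h\|_p\lesssim\|z\|_{L^p(\ell^2)}$. Moreover, $P_{k+j}z_{k'}$ equals $z_{k'}$ for $k'\le k-2$ and vanishes for $k'\ge k+3$. Therefore

$$
|Z_k-P_{k+j}h|\lesssim\sum_{|k'-k|\le2}Mz_{k'},
$$

where $M$ is the Hardy–Littlewood maximal operator. The $2$-variation of a sequence is at most twice its $\ell^2$ norm. So (O1), (O2), (O4) and the Fefferman–Stein vector-valued maximal inequality give

$$
[Z]\lesssim\|h\|_p+\|z\|_{L^p(\ell^2)}\lesssim\|w\|_{L^p(\ell^2)}\lesssim2^{-\eta|j|}\,\Pi .
$$

This proves (5.4) and Theorem 1. ∎

## 6. Proof of Theorem 2

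If (E) fails, then after permuting the inputs we are in one of two cases:

* **(a)** $p_1=\infty$;
* **(b)** all $p_i$ are finite and $p\le1$.

Suppose, for contradiction, that every $\Omega\in H^1_0$ has a finite best constant $C(\Omega)$.

For $f_i\in C_c^\infty$ and fixed $x$, the average $A_t^\Omega\vec f(x)$ is $O(t\|\Omega\|_1)$ and vanishes for large $t$. So $T^\Omega\vec f(x)$ exists and depends continuously on $\Omega\in H^1_0$. By Fatou's lemma, the sets $\{C(\Omega)\le K\}$ are closed. Baire's theorem and the quasi-triangle inequality then give

$$
C(\Omega)\lesssim\|\Omega\|_{H^1}. \tag{6.1}
$$

**A limit of atoms.** Let $e_1,e_2$ be the first two coordinate vectors of $\mathbb R^n$. Take $v=(\kappa_1e_1,\dots,\kappa_me_1)\in\mathbb S$ with $\kappa_1>0$, and put $\mathbf e=(e_2,0,\dots,0)\in v^\perp$. Let $\gamma\ge0$ be a nonzero, even, smooth function on $v^\perp$, supported in $\{|u|\le1/100\}$. Set $\alpha=-\partial_{\mathbf e}^2(\gamma*\gamma)$. Then $\int\alpha=0$, and

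$$
\beta(t):=\hat\alpha(t\mathbf e)=4\pi^2t^2\,\hat\gamma(t\mathbf e)^2
$$

is nonnegative on $\mathbb R$ and strictly positive on $[1,3]$.

For $0<\rho<1$, define a kernel homogeneous of degree $-d$ by

$$
K_\rho\big(t(v+\rho u)\big)=\rho^{1-d}t^{-d}\alpha(u)\qquad(t>0,\ u\in v^\perp),
$$

and set $K_\rho(y)=0$ when $y\cdot v\le0$. Then $K_\rho(y)\,dy=\alpha(u)\,du\,dt/t$. In particular, $K_\rho$ has integral zero over every annulus centred at the origin. Hence $\Omega_\rho=K_\rho|_{\mathbb S}$ is a bounded multiple of an atom of radius $\rho$. Moreover,

$$
T^{\Omega_\rho}\vec f(x)=\int_0^\infty\!\!\int_{v^\perp}\alpha(u)\prod_if_i(x-tv_i-t\rho u_i)\,du\,\frac{dt}t+c_\rho\prod_if_i(x).
$$

Here $c_\rho=\int\alpha(u)\log|v+\rho u|\,du=O(1)$ accounts for the difference between the truncations $|y|>\varepsilon$ and $t>\varepsilon$. By (6.1) and Hölder's inequality, the double integral defines operators that are bounded uniformly in $\rho$.

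Write $x=(s,x')\in\mathbb R\times\mathbb R^{n-1}$ and $u_i=(u_{i,1},u_i')$. Take $f_i(s,x')=g_i(\rho s,x')$, evaluate at $(s/\rho,x')$, and replace $t$ by $t/\rho$. By the Hölder relation, this does not change the operator norm. The $i$th factor becomes $g_i(s-t\kappa_i-\rho tu_{i,1},\,x'-tu_i')$.

For fixed $(s,x')$, the inner integral is $O(t)$ and vanishes for large $t$, uniformly in $\rho<\kappa_1/2$. So we may let $\rho\to0$. By Fatou's lemma, the operator

$$
U\vec g(s,x')=\int_0^\infty\!\!\int_{v^\perp}\alpha(u)\prod_ig_i(s-t\kappa_i,\,x'-tu_i')\,du\,\frac{dt}t
$$

satisfies $\|U\vec g\|_p\lesssim\prod_i\|g_i\|_{p_i}$ for $g_i\in C_c^\infty$.

**Test functions.** Let $\phi,h_1,\dots,h_N\in C_c^\infty(\mathbb R)$ be nonnegative, where $\phi$ is fixed and equals $1$ on $[-1,1]$. Let $\chi$ be smooth with $\mathbf 1_{[-2,2]^{n-1}}\le\chi\le\mathbf 1_{[-3,3]^{n-1}}$. With $x'=(x_2,\dots,x_n)$, put

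$$
g_1=\chi(x'/L)\sum_{k=1}^Nh_k(s)e^{2\pi i2^{-k}x_2},\qquad g_i=\chi(x'/L)\,\phi(s)\quad(i\ge2).
$$

For $|s|\le2^{N+1}$, only $t\le t_0$ contributes to $U\vec g$, where $t_0$ does not depend on $L$. Choose $L\ge t_0$ to be a multiple of $2^N$. For such $s$ and for $x'\in[-L,L]^{n-1}$, all the cutoffs $\chi$ in the integral equal $1$. Hence

$$
U\vec g(s,x')=\sum_{k=1}^Nc_k(s)e^{2\pi i2^{-k}x_2},\qquad
c_k(s)=\int_0^\infty\beta(2^{-k}t)\,h_k(s-t\kappa_1)\prod_{i\ge2}\phi(s-t\kappa_i)\,\frac{dt}t .
$$

For $0<q<\infty$, the $L^q$ mean over a period of a lacunary sum is comparable to the $\ell^2$ norm of its coefficients [22, Chapter V, §8]. For $q=\infty$ the lower bound still holds. The powers of $L$ cancel in the estimate for $U$, and we obtain, uniformly in $N$,

$$
\Big\|\Big(\sum_kc_k^2\Big)^{1/2}\Big\|_{L^p(|s|\le2^{N+1})}\lesssim
\begin{cases}\big\|\sum_kh_k\big\|_\infty&\text{in case (a)},\\[4pt] \big\|(\sum_kh_k^2)^{1/2}\big\|_{p_1}&\text{in case (b)}.\end{cases} \tag{6.2}
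$$

**Case (a).** Take $\kappa=(1,0,\dots,0)$ and $h_k(s)=h(-2^{-k}s)$, where $h$ is smooth and $\mathbf 1_{[1/2,3]}\le h\le\mathbf 1_{[1/4,4]}$. Then $\sum_kh_k\le5$. For $|s|\le1$, the range $2^k\le t\le2^{k+1}$ gives $c_k(s)\ge\int_1^2\beta(t)\,dt/t>0$. Thus (6.2) gives $\sqrt N\lesssim1$.

**Case (b).** Take $\kappa_i=m^{-1/2}$ for all $i$ and $h_k=\phi$ for all $k$. If $2^k\le s\sqrt m\le2^{k+1}$, the range $s\sqrt m\le t\le s\sqrt m+1$ gives $c_k(s)\gtrsim2^{-k}$. Since $p\le1$, the left side of (6.2) is
$$\gtrsim\Big(\sum_{k=1}^N2^{k(1-p)}\Big)^{1/p}\ge N.$$
Thus (6.2) gives $N\lesssim\sqrt N$.

Both conclusions are false for large $N$. ∎

## 7. Two consequences

For $\theta\in\mathbb S$, consider the truncated directional multilinear Hilbert transform

$$
H^\theta_{\varepsilon,R}\vec f(x)=\int_{\varepsilon<|t|<R}\prod_{i=1}^mf_i(x-t\theta_i)\,\frac{dt}t .
$$

When $\theta_1,\dots,\theta_m$ are linearly independent, this is the simplex Hilbert transform. The conjectured uniform bounds say that the associated form is a bounded function of $\theta$. Theorem 1 gives this with BMO in place of $L^\infty$.

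**Corollary 6.** *Assume* (E), *and let $\Lambda(\theta)=\int f_0\,H^\theta_{\varepsilon,R}\vec f$. Then, uniformly in $0<\varepsilon<R<\infty$,*

$$
\|\Lambda\|_{\mathrm{BMO}(\mathbb S)}\lesssim\|f_0\|_{p'}\prod_{i=1}^m\|f_i\|_{p_i}.
$$

*Proof.* Given an atom $\omega$, put $\Omega(\theta)=\omega(\theta)-\omega(-\theta)$. Then $\|\Omega\|_{H^1}\le2$ and
$$\int\omega\Lambda\,d\sigma=\int f_0\,(T_\varepsilon^\Omega-T_R^\Omega)\vec f.$$
Apply Theorem 1 and take the supremum over all atoms. ∎

The second consequence uses a recent preprint [18], on which nothing else in this paper depends. Its main theorem states that, for $r>2$, the $r$-variation of the annular truncations of $\int F(x+t,y)G(x,y+t)\,dt/t$ is bounded from $L^3(\mathbb R^2)\times L^3(\mathbb R^2)$ to $L^{3/2}(\mathbb R^2)$. With it, the full parity criterion of Dan and Xue extends to higher dimensions at the symmetric point.

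**Corollary 7 (using [18]).** *Let $m=2$, $n\ge2$ and $r>2$. Suppose that $\Omega\in L^1(\mathbb S)$ has even part $\Omega_e\in H^1_0$ and odd part $\Omega_o$. Then*

$$
\big\|V^r\big(T^\Omega_\varepsilon(f_1,f_2)\big)\big\|_{3/2}\lesssim\big(\|\Omega_e\|_{H^1}+\|\Omega_o\|_1\big)\|f_1\|_3\|f_2\|_3 .
$$

*Proof.* Theorem 1 handles $\Omega_e$. For the odd part,
$$T^{\Omega_o}_\varepsilon-T^{\Omega_o}_R=\tfrac12\int\Omega_o(\theta)H^\theta_{\varepsilon,R}\,d\sigma(\theta).$$
For almost every $\theta$, the vectors $\theta_1,\theta_2$ are linearly independent. A linear change of variables sends them to $-e_1,-e_2$, and it preserves the operator norm by the Hölder relation. Apply [18] in the first two variables and Hölder's inequality in the others. The resulting bound is independent of $\theta$, so Minkowski's inequality finishes the proof. ∎
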